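\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amssymb,mathtools,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\begin{document}

\title{Lang--Vojta inequalities for adjoint foliated structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ff$ be a foliation of general type with canonical singularities on a smooth projective threefold. We prove that, outside a proper closed subset, every subvariety tangent to $\Ff$ is of general type and has degree at most a constant times its canonical volume.

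We prove the same statement, and a Lang--Vojta inequality for tangent curves, for canonical adjoint foliated structures in any dimension. This covers corank one foliations with simple singularities, canonical foliations by curves on manifolds, nonsingular foliations, and algebraically integrable foliations. The proof combines residues along separatrices with a zero estimate on arithmetic jet spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec: intro}
The ground field is $\mathbb C$, except where we reduce modulo a prime.

The divisors $tK_{\Ff}+(1-t)K_X$ entered foliation theory through the Poincar\'e problem. Pereira and Svaldi used them to bound the degree of the general leaf of a non-isotrivial algebraically integrable plane foliation in terms of its genus \cite{PS19}. These \emph{adjoint foliated structures} now have a minimal model theory on surfaces \cite{SS23} and, for algebraically integrable foliations, in all dimensions \cite{CHL+24,CHL+25}.

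That theory controls the curves on which the adjoint canonical divisor is negative. It gives no upper bound for the degree of a curve tangent to $\Ff$. For varieties, such a bound is the content of the geometric conjectures of Lang and Vojta \cite{Lan86,Voj87}. In this paper we prove their foliated analogue for several classes of foliations. In dimension three the result reads as follows.

\begin{thm}\label{thm: threefold}
Let $\Ff$ be a foliation with canonical singularities on a smooth projective threefold $X$, and let $A$ be an ample divisor. Assume that $K_{\Ff}$ is big. Then there are a proper closed subset $Z\subset X$ and a constant $c$ such that every positive-dimensional subvariety $Y\not\subset Z$ tangent to $\Ff$ is of general type and satisfies
$$A^{\dim Y}\cdot Y\leq c\vol(K_{\widetilde Y}),$$
where $\widetilde Y$ is a resolution of $Y$. In particular, $Z$ contains all rational and elliptic curves tangent to $\Ff$.
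\end{thm}

The variety $X$ may be rational. The leaves may be Zariski dense, and a tangent curve need not move in its leaf.

The closest earlier results go back to Bogomolov \cite{Bog77} and McQuillan \cite{McQ98}, who treated curves tangent to foliations on surfaces; see also \cite{Bru99}. In higher dimension, Gasbarri, Pacienza and Rousseau studied transcendental maps from $\mathbb C^{\dim X-1}$ tangent to corank one foliations \cite{GPR13}, and Deng studied entire curves tangent to certain foliations by curves \cite{Den16}. In these works the tangent object has the dimension of the leaves. The difficult case of Theorem \ref{thm: threefold} is that of a curve in a leaf of larger dimension.

\medskip

\noindent\textbf{The inequality for adjoint foliated structures.} In arbitrary dimension we need a hypothesis on a resolution. Simple and canonical singularities are recalled in Section \ref{sec: prelim}.

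\begin{defn}\label{defn: admissible}
A foliation on a smooth projective variety is \emph{admissible} if it satisfies one of the following conditions.
\begin{enumerate}
\item It has corank one and simple singularities.
\item It is nonsingular.
\item It is induced by a morphism.
\item It has rank one and canonical singularities.
\end{enumerate}
An \emph{admissible resolution} of a foliation $\Ff$ on $X$ is a birational morphism $h\colon X_0\to X$ from a smooth projective variety such that $h^{-1}\Ff$ is admissible.
\end{defn}

Every algebraically integrable foliation has an admissible resolution. So does every corank one foliation on a projective threefold, by Cano's theorem \cite{Can04}.

\begin{thm}[Foliated Lang--Vojta inequality]\label{thm: main}
Let $(X,\Ff,t)$ be a projective canonical adjoint foliated structure such that $\Ff$ has an admissible resolution. Let $A$ be an ample divisor and $\epsilon>0$. Then there are a proper closed subset $Z\subset X$ and a constant $c$ such that
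$$\big(tK_{\Ff}+(1-t)K_X\big)\cdot B\leq c\max\{2g(B)-2,0\}+\epsilon A\cdot B$$
for every morphism from a smooth projective curve $B$ to $X$ whose image is tangent to $\Ff$ and not contained in $Z$.
\end{thm}

\begin{thm}[Tangent subvarieties]\label{thm: subvarieties}
In the setting of Theorem \ref{thm: main}, assume that $tK_{\Ff}+(1-t)K_X$ is big. Then there are a proper closed subset $Z\subset X$ and a constant $c$ such that every positive-dimensional subvariety $Y\not\subset Z$ tangent to $\Ff$ is of general type and satisfies $A^{\dim Y}\cdot Y\leq c\vol(K_{\widetilde Y})$.
\end{thm}

One cannot replace canonical by log canonical. A Lefschetz pencil of cubic surfaces in $\mathbb P^3$ defines an lc foliation with $K_{\Ff}=\Oo(2)$ and rational leaves.

\medskip

\noindent\textbf{An inequality on the ambient variety.} We deduce both theorems from the following statement, which involves no foliation. For a vector bundle $E$ on a curve we put $\mu^+(E):=\max\{\mu_{\max}(E),0\}$.

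\begin{thm}\label{thm: ambient}
Let $X$ be a smooth projective variety, $A$ a big divisor and $\epsilon>0$. Then there are a proper closed subset $Z\subset X$ and a constant $c$ with the following property. If $B\to Y\to X$ are morphisms of smooth projective varieties, $B$ is a curve, and the image of $B$ in $X$ is not contained in $Z$, then
$$K_X\cdot B\leq c\,\mu^+(\Omega_Y|_B)+\epsilon A\cdot B.$$
\end{thm}

For $Y=B$ this is the case $\Ff=T_X$ of Theorem \ref{thm: main}, and it implies the geometric Lang--Vojta conjecture for projective varieties. See \cite{Xie26} for a survey of the known cases of the related geometric Bombieri--Lang conjecture. The preprint \cite{Ent26}, which proves the Green--Griffiths--Lang conjecture for surfaces, refers to recent work of OpenAI on Vojta's conjecture. We have not seen that work, and we claim no priority for the unfoliated statement. We give a complete proof because we need it for every blow-up of $X$.

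We do not prove Theorem \ref{thm: main} for all canonical foliations. When both the rank and the corank are at least two, the residues of the Bott connection can be unbounded along the singular locus, and our argument does not apply. We also prove nothing about entire curves.

\medskip

\noindent\textbf{Sketch of the proofs.} For a corank one foliation we have $K_{\Ff}=K_X+N_{\Ff}$, and the degree of $N_{\Ff}$ on a tangent curve is a sum of residues. At a simple singularity the curve lies in a formal separatrix, and the residue is at most linear in the order of contact with $\Sing\Ff$. The separatrices need not be algebraic, or even convergent. However, their traces on exceptional divisors are algebraic. Blowing up these traces many times gives one smooth model $X'$ with $K_{\Ff}\cdot B\leq K_{X'}\cdot B$ for all tangent curves outside a closed subset. The idea of making residues harmless by repeated blow-ups comes from \cite{McQ98,Bru99}.

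To prove Theorem \ref{thm: ambient}, we reduce finitely many counterexamples modulo a large prime $p$. Since they lift to the Witt vectors, they induce maps between the arithmetic jet spaces of Greenberg and Buium \cite{Gre61,Bui96}. The use of such liftings to constrain subvarieties goes back to Raynaud \cite{Ray83}. We construct a jet differential twisted by a large multiple of $\epsilon A-K_X$. This step adapts Demailly's probabilistic estimate \cite{Dem11}, in an algebraic form close in spirit to \cite{Cad19}. The differential must vanish to high order along the jets of every counterexample.

With ordinary jets this would only produce a differential equation. On Witt vectors, the $p$-th power of the infinitesimal translation in one coordinate is the derivative in the next coordinate. At the first level this is the $p$-curvature of the torsor of Frobenius liftings \cite{OV07}. It lets us eliminate the jet variables one level at a time by Wronskians, as in Roth's lemma. What remains is a hypersurface of $X$ whose degree does not depend on $p$.

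\medskip

\noindent\textbf{Structure of the paper.} Section \ref{sec: prelim} fixes the notation. Section \ref{sec: jets} defines arithmetic jet differentials, and Section \ref{sec: zero} proves the zero estimate. Theorem \ref{thm: ambient} is proved in Section \ref{sec: ambient}. Section \ref{sec: residues} compares $K_{\Ff}$ with the canonical divisors of blow-ups of $X$. The remaining theorems are proved in Section \ref{sec: proofs}.

\section{Preliminaries}\label{sec: prelim}

\subsection{Curves and vector bundles}

\begin{nota}
The letter $B$ denotes a smooth connected projective curve. Given $f\colon B\to X$, we write $D\cdot B:=\deg f^*D$ and $E|_B:=f^*E$. For $b\in B$, we denote by $\ord_b$ the order at $b$ of the pullback of a function, an ideal or a divisor. If $X'\to X$ is birational and is an isomorphism over the generic point of $f(B)$, then $f$ lifts to $X'$, and we use the same notation there.
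\end{nota}

\begin{lem}\label{lem: flag}
Let $E$ be a vector bundle on $B$ and let $\mu>\mu_{\max}(E)$. Then there is a finite cover $B'\to B$, of some degree $m$, such that $E|_{B'}$ has a filtration whose quotients are line bundles of degree at most $m\mu$.
\end{lem}
\begin{proof}
Let $Q$ be the last quotient of the Harder--Narasimhan filtration of $E$, of rank $s$ and slope $\mu_0<\mu$. Let $\xi$ and $\varphi$ be the tautological class and the class of a fibre of $\mathbb P(Q)\to B$. For rational $\delta>0$, the class $\xi-(\mu_0-\delta)\varphi$ is ample. Intersecting $s-1$ general members of a large multiple of it gives a cover of some degree $m$ on which $E$ has a line bundle quotient of degree $m(\mu_0+(s-1)\delta)$. This is less than $m\mu$ for small $\delta$. The kernel has maximal slope at most $m\mu_{\max}(E)$, so we conclude by induction on the rank.
\end{proof}

\subsection{Foliations}

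A \emph{foliation} on a normal variety $X$ is a saturated subsheaf $\Ff\subset T_X$ closed under the Lie bracket, and $K_{\Ff}:=-\det\Ff$. We only consider subvarieties not contained in $\Sing X\cup\Sing\Ff$. Such a subvariety $Y$ is \emph{tangent} to $\Ff$ if $T_Y\subset\Ff$ at its general point. A \emph{tangent curve} is a non-constant morphism $B\to X$ whose image is tangent to $\Ff$.

\begin{defn}[cf. \cite{CHL+24}]
An \emph{adjoint foliated structure} $(X,\Ff,t)$ consists of a normal variety $X$, a foliation $\Ff$ and $t\in[0,1]$ such that $K:=tK_{\Ff}+(1-t)K_X$ is $\mathbb R$-Cartier. It is \emph{canonical} if
$$tK_{h^{-1}\Ff}+(1-t)K_{X'}\geq h^*K$$
for every proper birational morphism $h\colon X'\to X$ from a normal variety. The foliation $\Ff$ has \emph{canonical singularities} if $(X,\Ff,1)$ is canonical.
\end{defn}

\begin{defn}\label{defn: simple}
A corank one foliation on a smooth variety has \emph{simple singularities} if at each singular point there are formal coordinates $x_1,\dots,x_n$ and $2\leq\ell\leq n$ such that the conormal bundle is generated by
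$$\omega=x_1\cdots x_\ell\sum_{i=1}^{\ell}a_i\frac{dx_i}{x_i},$$
where one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $a_i=\lambda_i\in\mathbb C$, and $v\cdot\lambda\neq0$ for every $0\neq v\in\mathbb Z_{\geq0}^{\ell}$.
\item $a_i=q_i+\lambda_i\psi(x^q)$, where $0\neq q\in\mathbb Z_{\geq0}^{\ell}$, $\lambda\in\mathbb C^{\ell}$, and $\psi$ is a non-zero power series with $\psi(0)=0$. Moreover $(v\cdot q,v\cdot\lambda)\neq(0,0)$ for every $0\neq v\in\mathbb Z_{\geq0}^{\ell}$.
\end{enumerate}
\end{defn}

This includes the simple singularities of \cite{Can04,CS21}. Cano's theorem states that a corank one foliation on a smooth projective threefold acquires simple singularities after a sequence of blow-ups.

Suppose that $X$ is smooth, and put $N_{\Ff}:=\det(T_X/\Ff)=K_{\Ff}-K_X$. If $\omega$ is a local generator of $N_{\Ff}^{-1}$ and $v$ is a local section of $\Ff$, then $\iota_vd\omega$ is a multiple of $\omega$. This defines the \emph{Bott connection}. On a tangent curve $B$ it induces a meromorphic connection $\nabla\omega=\eta\otimes\omega$ with poles only over $\Sing\Ff$. The residue theorem gives
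\begin{equation}\label{eq: bott}
K_{\Ff}\cdot B=K_X\cdot B+\sum_{b\in B}\Res_b\eta.
\end{equation}
The residues can be computed with a formal generator $\omega$.

\section{Arithmetic jet differentials}\label{sec: jets}

In this section and the next, $k=\overline{\mathbb F}_p$ and $W=W(k)$. For a $k$-algebra $S$, we denote by $W_{r+1}(S)$ the ring of Witt vectors $a=(a_0,\dots,a_r)=\sum V^j[a_j]$. Give $a_i$ and $b_i$ degree $p^i$. Then $(a\pm b)_j$ is homogeneous of degree $p^j$, and $(ab)_j$ is bihomogeneous of bidegree $(p^j,p^j)$. We also have
\begin{equation}\label{eq: witt}
V^i[a]\cdot V^j[b]=V^{i+j}\big[a^{p^j}b^{p^i}\big].
\end{equation}
In particular, the kernel of $W_{r+1}(S)\to S$ is nilpotent.

\begin{lem}\label{lem: subring}
Let $\nu\colon S\to[0,\infty]$ vanish on $k$ and satisfy $\nu(ab)\leq\nu(a)+\nu(b)$ and $\nu(a+b)\leq\max\{\nu(a),\nu(b)\}$. Then the vectors $a$ with $\nu(a_j)\leq jp^j$ for all $j$ form a $W$-subalgebra of $W_{r+1}(S)$.
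\end{lem}
\begin{proof}
The set contains $W_{r+1}(k)$. It is an additive subgroup because $(a\pm b)_j$ is homogeneous of degree $p^j$ and only involves components of index at most $j$. It is then closed under products by \eqref{eq: witt}.
\end{proof}

Let $\Xx$ be a smooth $W$-scheme of relative dimension $n$, with special fibre $X_k$. Its $r$-th \emph{arithmetic jet space} is the $k$-scheme $J^r\Xx$ defined by
$$J^r\Xx(S)=\Xx(W_{r+1}(S)).$$
Let $\Uu\subset\Xx$ be an affine open subset with \'etale coordinates $x=(x_1,\dots,x_n)$. Evaluating $g\in\Oo(\Uu)$ at the universal point $\zeta$ gives a Witt vector $g(\zeta)=(g_0,\dots,g_r)$ of functions on $J^r\Uu$. Since $x$ is \'etale,
$$\Oo(J^r\Uu)=\Oo(U_k)[x_{l,j}\mid 1\leq l\leq n,\ 1\leq j\leq r].$$
We give $x_{l,j}$ the \emph{weight} $jp^j$, and the elements of $\Oo(U_k)$ weight zero. We write $D_b$ for the Hasse derivatives with respect to $x$.

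\begin{lem}\label{lem: weight}
For $g\in\Oo(\Uu)$, the function $g_j$ has weight at most $jp^j$. If $j\geq1$, then
\begin{equation}\label{eq: triangular}
g_j=\sum_{l}\Big(\frac{\partial g}{\partial x_l}\Big)_0^{p^j}x_{l,j}+R,\qquad R\in\Oo(U_k)[x_{l,i}\mid i<j].
\end{equation}
\end{lem}
\begin{proof}
Let $\zeta^0\in\Uu(W_{r+1}(\Oo(U_k)))$ be the lift of the tautological point with coordinates $[x_{l,0}]$. Put $y_l=(0,x_{l,1},\dots,x_{l,r})$. Taylor's formula gives the finite sum $g(\zeta)=\sum_b(D_bg)(\zeta^0)y^b$. The first assertion now follows from Lemma \ref{lem: subring}, applied to the weight.

For the second, work in $W_{j+1}$, where the ideal $V^j$ has square zero. Expand $g$ to first order at the point obtained by setting $x_{l,j}=0$ for all $l$, and use \eqref{eq: witt}.
\end{proof}

By Lemma \ref{lem: weight}, the functions of weight at most $w$ do not depend on the coordinates. They form a vector bundle $\Ee_w(\Xx)$ on $X_k$. We omit $r$ from the notation.

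\begin{prop}\label{prop: filtration}
\begin{enumerate}
\item A morphism $f\colon\Yy\to\Xx$ of smooth $W$-schemes induces a map $f^*\Ee_w(\Xx)\to\Ee_w(\Yy)$.
\item The bundle $\Ee_w(\Xx)$ has a filtration with quotients
$$\bigotimes_{j=1}^r\operatorname{Sym}^{a_j}\big(F^{j*}\Omega_{X_k}\big),\qquad\sum_j jp^ja_j\leq w,$$
where $F$ is the absolute Frobenius.
\item Suppose that the pullback of $\Omega_{X_k}$ to some scheme has a filtration with line bundle quotients $L_1,\dots,L_n$. Then the pullback of $\Ee_w(\Xx)$ has a filtration with one quotient $\sum_lb_lL_l$ for each array $(a_{l,j})$ of non-negative integers with $\sum jp^ja_{l,j}\leq w$. Here $b_l=\sum_jp^ja_{l,j}$. In particular, $\sum_l b_l\leq w$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from Lemma \ref{lem: weight}. For (2), let $a_j$ be the degree of a monomial in $x_{1,j},\dots,x_{n,j}$, and order the tuples $(a_r,\dots,a_1)$ lexicographically. By \eqref{eq: triangular}, a change of coordinates preserves the resulting filtration. On the quotients it acts through the Frobenius twists of the Jacobian matrix. Part (3) follows from (2).
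\end{proof}

\section{A zero estimate on Witt vectors}\label{sec: zero}

Write $\mathbf x_j=(x_{1,j},\dots,x_{n,j})$, so that $k[\mathbf x_0,\dots,\mathbf x_r]$ is the coordinate ring of the group $W_{r+1}^n$. The \emph{degree} of a polynomial is defined by $\deg x_{l,j}=p^j$. It should not be confused with the weight.

Let $\theta=(\theta_{l,j})$ be a second set of variables, and let $|a|:=\sum p^ja_{l,j}$ be the degree of the monomial $\theta^a$. For $\zeta\in W_{r+1}(k)^n$, let $\ord_\zeta Q$ be the least degree of a monomial occurring in $Q(\zeta+\theta)$. Here $+$ is the addition of Witt vectors. We denote by $\zeta_0\in k^n$ the zeroth component of $\zeta$.

\begin{thm}\label{thm: zero}
Given $n\geq1$, $r\geq0$ and $C\geq1$, there is an integer $m_0$ with the following property. Let $p>m_0$, let $N>0$, and let $Q\in k[\mathbf x_0,\dots,\mathbf x_r]$ be non-zero of degree at most $CN$. Then there is a non-zero $Q_0\in k[\mathbf x_0]$ of degree at most $m_0$ such that $Q_0(\zeta_0)=0$ whenever $\ord_\zeta Q\geq N$.
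\end{thm}

\begin{proof}
We use induction on $r$. Let $\Sigma$ be the set of $\zeta$ with $\ord_\zeta Q\geq N$, and put $C':=(2n+3)C$.

\medskip

\noindent\textbf{Step 1}. We find a non-zero polynomial $Q'$ with
\begin{equation}\label{eq: normalized}
\deg Q'\leq C'p^r\quad\text{and}\quad\ord_\zeta Q'\geq2p^r\ \text{ for all }\zeta\in\Sigma.
\end{equation}

Let $q\geq N$ be a power of $p$. Choose an integer $s$ with $(2n+2)qp^r\leq sN\leq(2n+3)qp^r$. Write
$$Q^s=\sum_ax^aQ_a^q,$$
where all the exponents in $x^a$ are less than $q$. Let $Q'$ be any non-zero $Q_a$. Then $\deg Q'\leq sCN/q\leq C'p^r$.

Fix $\zeta\in\Sigma$, and identify $k[x]$ with $k[\theta]$ by $x=\zeta+\theta$. We can also write $Q^s=\sum_b\theta^bR_b^q$, with all exponents in $\theta^b$ less than $q$. Different summands have no monomial in common, and $|b|\leq2nqp^r$. Hence
$$\ord_\zeta R_b\geq\frac{sN-2nqp^r}{q}\geq2p^r.$$
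If $\theta^b=\sum_ax^ac_{ab}^q$, then $Q_a=\sum_bc_{ab}R_b$. This proves \eqref{eq: normalized}. For $r=0$ we take $Q_0=Q'$. From now on $r\geq1$.

\medskip

\noindent\textbf{Step 2}. We eliminate $\mathbf x_r$.

Differentiate the translation by $V^{r-1}[u]$ in the $l$-th factor at $u=0$. The result is the invariant vector field
$$\partial_l=\frac{\partial}{\partial x_{l,r-1}}-x_{l,r-1}^{p-1}\frac{\partial}{\partial x_{l,r}}.$$
It is homogeneous of degree $-p^{r-1}$. By invariance it has the same expression in the coordinates $\theta$, so it lowers $\ord_\zeta$ by at most $p^{r-1}$. Since $(p-1)!=-1$ in $k$,
\begin{equation}\label{eq: curvature}
\partial_l^p=\frac{\partial}{\partial x_{l,r}}.
\end{equation}

Let $\mathbb K=k(\mathbf x_0,\dots,\mathbf x_{r-1})$. The polynomials in $\mathbb K[\mathbf x_r]$ of ordinary degree at most $C'$ form a $\mathbb K$-vector space whose dimension $\nu$ depends only on $n$ and $C'$. This space contains $Q'$ and is stable under the $\partial_l$. We may assume that $p>\max\{C',\nu\}$.

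Let $M_i$ be the $\mathbb K$-span of the derivatives of $Q'$ of order at most $i$ in $\partial_1,\dots,\partial_n$. Then $M_i=M_{i+1}$ for some $i<\nu$. As $\partial_l(\mathbb K)\subset\mathbb K$, this $M_i$ is stable under the $\partial_l$. By \eqref{eq: curvature} it is stable under the $\partial/\partial x_{l,r}$. Since $M_i\neq0$ and $p>C'$, it follows that $1\in M_i$.

Choose a basis $G_1,\dots,G_e$ of $M_i$ among these derivatives. Let $Q''\in k[\mathbf x_0,\dots,\mathbf x_{r-1}]$ be a non-zero $e\times e$ minor of their matrix of coefficients. By Cramer's rule, $Q''$ is a combination of $G_1,\dots,G_e$ with polynomial coefficients. Therefore
$$\deg Q''\leq\nu C'p^r\quad\text{and}\quad\ord_\zeta Q''\geq2p^r-\nu p^{r-1}\geq p^r\ \text{ for all }\zeta\in\Sigma.$$
The order of $Q''$ at $\zeta$ equals its order at the image of $\zeta$ in $W_r(k)^n$. We conclude by applying the case $r-1$ to $Q''$, with the constant $\nu C'$ and with $N=p^r$.
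\end{proof}

\section{The ambient inequality}\label{sec: ambient}

In this section we prove Theorem \ref{thm: ambient}. A big divisor is $\mathbb Q$-linearly equivalent to the sum of an ample and an effective $\mathbb Q$-divisor. So we may assume that $A$ is very ample. Let $n=\dim X$.

\subsection{Set-up}\label{subsec: setup}

We fix the following data over $\mathbb C$.
\begin{enumerate}[label=(\alph*)]
\item A birational morphism $\rho\colon X'\to X$ from a smooth projective variety such that $\rho^*\Omega_X$ has a filtration with line bundle quotients $L_1,\dots,L_n$. It is obtained by resolving a rational section of the flag bundle.
\item A very ample divisor $H$ on $X'$ with all $H\pm L_l$ ample, and an integer $e>0$ with $|e\rho^*A-H|\neq\emptyset$.
\item An integer $m\geq(e+1)/\epsilon$. We put $L:=eA-mK_X$.
\item A finite morphism $\pi\colon X\to\mathbb P^n$ with $\pi^*\Oo(1)=\Oo(A)$, affine coordinates $x$ on $\mathbb A^n\subset\mathbb P^n$, and a non-zero polynomial $h(x)$ such that $\pi$ is \'etale on $U:=\pi^{-1}(\mathbb A^n\setminus\{h=0\})$. Both $A$ and $K_X$ are trivialized on $U$.
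\item For each component $\Delta$ of $X\setminus U$, an affine open set $U_\Delta$ meeting $\Delta$, with $U_\Delta\setminus\Delta\subset U$. On it we fix \'etale coordinates $x'$, an equation $s$ of $\Delta$, and a trivialization of $L$.
\end{enumerate}

These data, and any finite amount of further data, are defined over a finitely generated subring $R\subset\mathbb C$ that is smooth over $\mathbb Z$. By smoothness, every homomorphism $R\to k=\overline{\mathbb F}_p$ lifts to $R\to W$. A \emph{general reduction} is the base change along such a lift, after $R$ has been localized enough. Then the properties above persist, the varieties and the divisors $\Delta$ stay integral, and $p$ is as large as we wish. We use calligraphic letters for the resulting $W$-schemes.

In this section a \emph{constant} depends only on the data (a)--(e). It does not depend on the reduction or on the weight $w$.

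\subsection{Existence of jet differentials}

\begin{prop}\label{prop: existence}
There are constants $r\geq1$ and $\gamma>0$ such that, for a general reduction and all $w\gg0$,
$$H^0\big(X_k,\Ee_w(\Xx)\otimes\Oo(dL)\big)\neq0,\qquad\text{where }d:=\lfloor\gamma w/m\rfloor.$$
\end{prop}

\begin{proof}
\noindent\textbf{Step 1}. We choose $r$.

Let $u=(u_{l,j})$ be uniformly distributed in the simplex $\{u\in\mathbb R_{\geq0}^{nr}\mid\sum u_{l,j}\leq1\}$. Put $\sigma=nr+1$. Each $u_{l,j}$ has mean $1/\sigma$, variance at most $1/\sigma^2$, and $L^{2n}$-norm at most $2n/\sigma$. Distinct coordinates are negatively correlated. Define
$$\gamma:=\frac1\sigma\sum_{j=1}^r\frac1j,\qquad\beta_l:=\frac1\gamma\sum_{j=1}^r\frac{u_{l,j}}j,\qquad\beta:=\sum_{l=1}^n|\beta_l-1|.$$
Then $\beta_l$ has mean $1$, variance at most $2(\sum_{j\leq r}1/j)^{-2}$, and $L^{2n}$-norm at most $2n$. So $\beta\to0$ in probability as $r\to\infty$, and $\beta$ stays bounded in $L^{2n}$. By the Cauchy--Schwarz inequality we can fix $r$ such that
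\begin{equation}\label{eq: probability}
\kappa:=2^{-n}\,\mathbb P\Big(\beta\leq\frac1{2m}\Big)-(6m)^n\,\mathbb E\Big(\beta^n\mathbf 1_{\beta>\frac1{2m}}\Big)>0.
\end{equation}

\medskip

\noindent\textbf{Step 2}. We estimate the cohomology of line bundles on $X'_k$.

Fix a general reduction. By Fujita's vanishing theorem \cite{Fuj83} and Castelnuovo--Mumford regularity, there is $b_0$ such that $b_0H+G$ is globally generated and has no higher cohomology for every nef divisor $G$. The number $b_0$ may depend on $p$.

Suppose that $bH+M$ and $bH-M$ are nef, and put $b'=\lceil b\rceil+b_0$. Take $T\in|b'H|$. Since $b'H-M$ is globally generated,
\begin{equation}\label{eq: h1}
h^1(M)\leq h^0(T,M+b'H)\leq h^0(T,2b'H)\leq h^0(2b'H).
\end{equation}

\medskip

\noindent\textbf{Step 3}. We count sections.

By Proposition \ref{prop: filtration}(3), the bundle $\mathcal V:=\rho^*\Ee_w(\Xx)\otimes\Oo(dH-md\rho^*K_X)$ has a filtration with quotients
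$$M=dH+\sum_l(b_l-md)L_l.$$
They are indexed by the points $u_{l,j}=jp^ja_{l,j}/w$ of the simplex. These points become equidistributed as $w\to\infty$. The number $\beta':=\sum_l|b_l/(md)-1|$ equals $\beta(u)+o(1)$, uniformly in $u$.

The divisors $M-d(1-m\beta')H$ and $d(1+m\beta')H\pm M$ are nef. Put $v:=d^nH^n/n!$. If $\beta'\leq1/(2m)$, then $h^1(M)=0$ and $h^0(M)\geq(2^{-n}-o(1))v$. Otherwise $2(1+m\beta')\leq6m\beta'$, and \eqref{eq: h1} gives $h^1(M)\leq((6m\beta')^n+o(1))v$. Hence
$$h^0(\mathcal V)\geq\sum_M\big(h^0(M)-h^1(M)\big)\geq(\kappa-o(1))\,v\operatorname{rank}\mathcal V>0.$$
The proposition follows because $|e\rho^*A-H|\neq\emptyset$ and $\rho_*\Oo_{X'_k}=\Oo_{X_k}$.
\end{proof}

\subsection{Derivatives of a jet differential}

Fix a non-zero section $P$ as in Proposition \ref{prop: existence}. We regard it as a function on $J^r\Uu$. Since $x$ is \'etale, the translation by $\theta$ on $W_{r+1}^n$ lifts to a homomorphism
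$$\tau\colon\Oo(J^r\Uu)\to\Oo(J^r\Uu)[[\theta]],$$
compatible with localization. Let $\theta_l$ denote the Witt vector $(\theta_{l,0},\dots,\theta_{l,r})$. For a function $g$ on an open subset of $\Uu$, Taylor's formula gives
\begin{equation}\label{eq: taylor}
(\tau(g_0),\dots,\tau(g_r))=\sum_{b\in\mathbb Z_{\geq0}^n}(D_bg)(\zeta)\,\theta_1^{b_1}\cdots\theta_n^{b_n}.
\end{equation}
The sum is finite modulo each power of the ideal $(\theta_{l,j})$. Write $\tau(P)=\sum_aP_a\theta^a$, where $\theta^a$ runs over the monomials in the $\theta_{l,j}$.

\begin{lem}\label{lem: derivatives}
There are integer constants $C_1,C_2>0$ with the following properties.
\begin{enumerate}
\item Each $P_a$ extends to a section of $\Ee_w(\Xx)\otimes\Oo(dL+C_1|a|A)$ on $X_k$, after multiplication by a unit on $U_k$.
\item The function $P$ divides, in $\Oo(J^r\Uu)$, a non-zero polynomial $Q\in k[\mathbf x_0,\dots,\mathbf x_r]$ of degree at most $C_2w$.
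\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem: subring} to \eqref{eq: taylor}, taking for $\nu$ the supremum of the weights of the coefficients of a series. We see that $\tau$ does not increase weights. So $P_a$ has weight at most $w$.

It remains to bound poles along each component $\Delta$ of $X_k\setminus U_k$. We work on $\Uu_\Delta$ and measure the pole order of an element of $\Oo(J^r\Uu_\Delta)[1/s_0]$ along $s_0=0$. We have $P=u_0^dP'$, where $P'$ is a regular section of $\Ee_w(\Xx)$ on $U_{\Delta,k}$, and $u$ is a fixed unit on $\Uu_\Delta$ times a fixed integral power of $s$.

Write $s(\zeta)=[s_0](1+y)$ with $y=(0,s_1/s_0^p,\dots,s_r/s_0^{p^r})$. The vector $y$ is nilpotent. By Lemma \ref{lem: subring}, applied to the pole order, the $j$-th component of any integral power of $1+y$ has a pole of order at most $jp^j$. Consequently, for any $C\geq0$,
\begin{equation}\label{eq: poles}
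g\in s^{-C}\Oo(\Uu_\Delta)\ \Longrightarrow\ g_j\text{ has a pole of order at most }(C+r)p^j.
\end{equation}

(1) We claim that there is a constant $C$ such that
\begin{equation}\label{eq: hasse}
s^{C(b_1+\dots+b_n)}D_bg\in\Oo(\Uu_\Delta)\quad\text{for all }g\in\Oo(\Uu_\Delta)\text{ and all }b.
\end{equation}
Let $C_0$ bound the pole orders of $x$ and of the inverse of the matrix $\mathsf J=\partial x/\partial x'$. The Hasse derivatives of $x$ of order $i$ with respect to $x'$ have poles of order at most $C_0+i$. Put $C'=2C_0+2$ and $C=C'+C_0$, and consider the equation of formal series
$$x(x'+s^{C'}\xi)=x(x')+s^C\xi'.$$
After multiplication by $s^{-C'}\mathsf J^{-1}$, it reads $\xi+O(\xi^2)=s^{C_0}\mathsf J^{-1}\xi'$, with coefficients in $\Oo(\Uu_\Delta)$. So it has a solution $\xi$ with entries in $\Oo(\Uu_\Delta)[[\xi']]$. This proves \eqref{eq: hasse}.

Let $\Lambda$ be the ring of series $\sum c_a\theta^a$ in which $c_a$ has a pole of order at most $(C+r)|a|$. By \eqref{eq: poles} and the bihomogeneity of Witt multiplication, the components of $s(\zeta)^{-C}\theta_l$ lie in $\Lambda$. Now \eqref{eq: taylor} and \eqref{eq: hasse} show that $\tau$ maps $\Oo(J^r\Uu_\Delta)$ into $\Lambda$. By \eqref{eq: hasse} and $r\geq1$, the series $\tau(s_0)/s_0$ also lies in $\Lambda$. Its constant term is $1$, so it is a unit of $\Lambda$. Hence $\tau(P)\in u_0^d\Lambda$.

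Thus $P_a$, viewed as a rational section of $\Ee_w(\Xx)\otimes\Oo(dL)$, has a pole of order at most $(C+r)|a|$ along $\Delta$. Since $X\setminus U$ is the support of a member of $|(1+\deg h)A|$, this proves (1).

(2) Apply \eqref{eq: triangular} to the functions $x_l$, in the coordinates $x'$. Solving for $x'_{l,j}$ expresses it through the $x_{l',j}$ and through monomials of weight at most $jp^j$ in the $x'_{l',i}$ with $i<j$. By \eqref{eq: poles}, the coefficients have poles of order at most a constant times $p^j$.

By induction on $j$, each $x'_{l,j}$ is therefore a polynomial in $\mathbf x_1,\dots,\mathbf x_j$ whose coefficients have poles along $\Delta$ of order at most a constant times $p^j$. So the coefficients of $P\in\Oo(U_k)[\mathbf x_1,\dots,\mathbf x_r]$ have poles of order at most a constant times $w$.

Hence there are constants $C_3,C_4$ such that the coefficients of $h(\mathbf x_0)^{C_3w}P$ lie in $H^0(X_k,\Oo(C_4wA))$. Let $Q$ be the norm of this polynomial under the finite flat morphism $\pi$. It is non-zero, it is divisible by $P$, and its degree is at most $(C_4+1)w\deg\pi$.
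\end{proof}

\subsection{Proof of the ambient inequality}

\begin{proof}[Proof of Theorem \ref{thm: ambient}]
Put $c:=2/\gamma$. Let $m_0$ be given by Theorem \ref{thm: zero} for $n$, $r$ and $C=cmC_1C_2$. Call $B\to Y\to X$ \emph{bad} if the image of $B$ meets $U$ and
$$(K_X-\epsilon A)\cdot B>c\,\mu^+(\Omega_Y|_B).$$
It is enough to find a non-zero polynomial in $x$ of degree at most $m_0$ that vanishes on all bad curves. We then take for $Z$ the union of its zero locus and $X\setminus U$.

Suppose that there is none. The space of such polynomials has finite dimension, so there are finitely many bad $B_i\to Y_i\to X$ for which
\begin{equation}\label{eq: injective}
H^0(\mathbb P^n,\Oo(m_0))\to\bigoplus_iH^0(B_i,\Oo(m_0A))
\end{equation}
is injective. Replacing $B_i$ by a finite cover preserves both properties. By Lemma \ref{lem: flag}, we may therefore assume that $\Omega_{Y_i}|_{B_i}$ has a filtration by line bundles of degree at most $\mu_i$, where
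$$\mu_i>0\quad\text{and}\quad(K_X-\epsilon A)\cdot B_i>c\mu_i.$$

Take a general reduction of all these data, with $p>m_0$ and with \eqref{eq: injective} still injective. Take $w\gg0$, so that $cmd\geq w$, and take $P$ as above.

Let $|a|<d/C_1$. By Lemma \ref{lem: derivatives}(1) and Proposition \ref{prop: filtration}(1), $P_a$ induces a section of
$$\Ee_w(\Yy_i)|_{B_{i,k}}\otimes\Oo(dL+C_1|a|A).$$
By Proposition \ref{prop: filtration}(3), this bundle has a filtration by line bundles of degree at most
$$w\mu_i+d\big((e+1)A-mK_X\big)\cdot B_i\leq w\mu_i-md\,(K_X-\epsilon A)\cdot B_i<0.$$
So the section is zero.

Let $b\in B_i(k)$ map to $U_k$. Choose a point of $J^r\Yy_i(k)$ over the image of $b$, and let $\zeta\in J^r\Uu(k)$ be its image. We have shown that $P_a(\zeta)=0$ for $|a|<d/C_1$. The polynomial $Q$ of Lemma \ref{lem: derivatives}(2) thus satisfies
$$\ord_{x(\zeta)}Q\geq N:=d/C_1\quad\text{and}\quad\deg Q\leq C_2w\leq CN.$$
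By Theorem \ref{thm: zero}, a non-zero polynomial of degree at most $m_0$ vanishes on all the $B_{i,k}$. This contradicts the injectivity of \eqref{eq: injective} over $k$.
\end{proof}

\section{Tangent curves through the singular locus}\label{sec: residues}

In this section $X$ is smooth and projective.

\subsection{Corank one foliations}

Let $\Ff$ have corank one and simple singularities. We first describe its singular locus after toric blow-ups.

\begin{lem}\label{lem: toric}
Use the notation of Definition \ref{defn: simple} at a point $x\in X$. Let $\widehat X'\to\Spec\widehat\Oo_{X,x}$ be a sequence of blow-ups, each along a stratum of the total transform of $\{x_1\cdots x_\ell=0\}$. Then the singular locus of the induced foliation is the singular locus of the reduced total transform.
\end{lem}
\begin{proof}
Each chart is given by a monomial substitution whose matrix is unimodular with non-negative entries. In the new coordinates $x'$, the form $\sum a_i\,dx_i/x_i$ becomes $\sum a_i'\,dx'_i/x'_i$. The $a_i'$ have the same shape as the $a_i$, with new vectors $q',\lambda'$ satisfying the same non-resonance condition.

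So $a_i'$ is a unit, unless we are in case (ii) and $q_i'=0$. In that case it is a unit times a monomial not involving $x_i'$. Therefore $x_1'\cdots x_\ell'\sum a_i'\,dx_i'/x_i'$ vanishes exactly where two of the $x_i'$ vanish.
\end{proof}

Let $I$ be the ideal of $\Sing\Ff$ with its reduced structure.

\begin{lem}\label{lem: residue}
There is a constant $C$ such that $|\Res_b\eta|\leq C\ord_bI$ for every tangent curve $B$ and every $b\in B$. If $b$ maps to a singular point, then exactly one of $x_1,\dots,x_\ell$ vanishes identically on the formal germ of $B$ at $b$.
\end{lem}
\begin{proof}
Over a nonsingular point the residue is zero. Suppose that $b$ maps to a singular point, and put $v_i=\ord_bx_i\geq1$. If $v_1,\dots,v_\ell$ were all finite, then the pullback of $\sum a_i\,dx_i/x_i$ would have residue $\sum a_i(0)v_i\neq0$. This contradicts tangency. If two of them were infinite, then $B$ would map into $\Sing\Ff$. So we may assume that only $v_1$ is infinite, and then $\ord_bI=v_2+\dots+v_\ell$.

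Along $\{x_1=0\}$ we have $\omega=a_1x_2\cdots x_\ell\,dx_1$ and $d\omega=\eta\wedge\omega$, where
$$\eta=d\log(a_1x_2\cdots x_\ell)-\sum_{i\geq2}\frac{a_i}{a_1}\frac{dx_i}{x_i}.$$
In case (i), and in case (ii) with $q_1>0$, the $a_i$ are constant on $\{x_1=0\}$ and $a_1\neq0$. In case (ii) with $q_1=0$, we have $\lambda_1\neq0$, and with $s=x^q$ we get
$$\eta=d\log\psi(s)-\frac{ds}{\lambda_1s\psi(s)}+\sum_{i\geq2}\Big(1-\frac{\lambda_i}{\lambda_1}\Big)\frac{dx_i}{x_i}.$$
Pulling back a Laurent form in $s$ multiplies its residue by $\ord_bs=\sum_{i\geq2} q_iv_i$. In every case $\Res_b\eta$ is a linear function of $v_2,\dots,v_\ell$, with coefficients depending only on the normal form.

It remains to see that only finitely many germs occur, up to isomorphism. The formal vector fields $\partial/\partial x_j$ with $j>\ell$ are tangent to $\Ff$. By flatness of completion, there are regular vector fields tangent to $\Ff$ with the same values at the point. Their flows preserve $\Ff$. They act locally transitively on the set of singular points with the given value of $\ell$, which is locally closed and smooth of dimension $n-\ell$. These sets have finitely many connected components.
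\end{proof}

\begin{prop}\label{prop: corank one}
There is a birational morphism $X'\to X$ from a smooth projective variety, which is an isomorphism outside $\Sing\Ff$, such that $K_{\Ff}\cdot B\leq K_{X'}\cdot B$ for every tangent curve $B$.
\end{prop}
\begin{proof}
\noindent\textbf{Step 1}. We separate the formal separatrices $\{x_i=0\}$.

Let $\Sigma_j$ be the set of singular points with $\ell\geq j$. It is the locus where the reduced scheme $\Sing\Ff$ has multiplicity at least $\binom j2$. So it is closed, and formally it is the union of the $j$-fold intersections of the separatrices. Blow up $\Sigma_n$, and then the strict transforms of $\Sigma_{n-1},\dots,\Sigma_2$ in turn. All the centres are smooth. We obtain $X_1\to X$, with induced foliation $\Ff_1$ and reduced exceptional divisor $E=\sum E_j$.

The model $X_1$ has the following properties. The divisor $E$ has simple normal crossings. Over each $\Spec\widehat\Oo_{X,x}$, the morphism is as in Lemma \ref{lem: toric}, and the strict transform $\widehat S$ of $\{x_1\cdots x_\ell=0\}$ is smooth.

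The ideal $I\Oo_{X_1}$ has cosupport $E$. So there is a constant $C'$ such that $\ord_bI\leq C'\ord_bE$ for all $B$ and $b$.

\medskip

\noindent\textbf{Step 2}. We blow up the traces of $\widehat S$.

Let $T_j$ be the closure of $(\Sing\Ff_1\cap E_j)\setminus\bigcup_{i\neq j}E_i$. It is algebraic. By Lemma \ref{lem: toric}, its base change to $\Spec\widehat\Oo_{X,x}$ is $\widehat S\cap E_j$. In particular, it is smooth of codimension two, or empty. Blow up $T_1$, then the strict transform of $T_2$, and so on. The result $X_2$ again has the properties listed in Step 1.

Let $y$ and $u_j$ be local equations of $\widehat S$ and of the $E_j$. Near the strict transform of $\widehat S$, the morphism $X_2\to X_1$ is given by $y=y'\prod_ju_j$, and the other coordinates are unchanged. If $b$ maps to $\Sing\Ff$, then the germ of $B$ at $b$ lies in $\widehat S$ by Lemma \ref{lem: residue}. Hence
$$\ord_bK_{X_2/X_1}=\ord_bE,$$
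and the reduced exceptional divisor of $X_2\to X$ also has order $\ord_bE$ at $b$.

\medskip

\noindent\textbf{Step 3}. Perform Step 2 a total of $N\geq CC'$ times, with $C$ as in Lemma \ref{lem: residue}, and call the result $X'$. Then
$$\ord_bK_{X'/X}\geq N\ord_bE\geq C\ord_bI\geq|\Res_b\eta|$$
for all $b\in B$. The proposition follows from \eqref{eq: bott}.
\end{proof}

\subsection{Foliations by curves}

\begin{prop}\label{prop: rank one}
Let $\Ff$ have rank one and canonical singularities, and let $N$ be a positive integer. Then there are a birational morphism $X'\to X$ from a smooth projective variety and a proper closed subset $Z\subset X$ such that
$$K_{\Ff}\cdot B\leq2g(B)-2+\frac1NK_{X'/X}\cdot B$$
for every tangent curve $B$ that does not map into $Z$.
\end{prop}
\begin{proof}
Let $f\colon B\to X$ be a tangent curve, $z$ a local parameter at $b\in B$, and $\partial$ a local generator of $\Ff$. Write $f_*(d/dz)=\varphi\,\partial$ and put $m_b:=-\ord_b\varphi$. Then
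$$K_{\Ff}\cdot B=2g(B)-2+\sum_bm_b.$$
For every regular function $g$ near $f(b)$ we have
\begin{equation}\label{eq: orders}
\ord_b\partial g\geq m_b\quad\text{and}\quad\ord_b\partial g\geq\ord_bg+m_b-1.
\end{equation}
In particular, $f(b)\in\Sing\Ff$ if $m_b\geq1$. It suffices to find $X'$ with $\ord_bK_{X'/X}\geq Nm_b$ whenever $m_b\geq1$. This inequality persists on higher smooth models, so we may treat two cases separately. We let $Z$ contain $\Sing\Ff$ and the images of all exceptional loci.

\medskip

\noindent\textbf{Case 1}. $m_b=1$. Construct smooth models $X_N\to\dots\to X_0=X$ such that $X_{i+1}\to X_i$ principalizes the ideal of the singular locus of the induced foliation $\Ff_i$. Since $\Ff$ is canonical, a local generator of $\Ff_i$ is a regular multiple of $\partial$. So the number $m_b$ computed on $X_i$ is still at least $1$. Thus $b$ maps to $\Sing\Ff_i$, which has codimension at least two, and $\ord_bK_{X_{i+1}/X_i}\geq1$. Hence $\ord_bK_{X_N/X}\geq N$.

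\medskip

\noindent\textbf{Case 2}. $m_b\geq2$. Cover $X$ by finitely many affine open sets with \'etale coordinates $x$ and a generator $\partial$. On each of them put
$$\mathfrak a:=(\partial^{2N}x_1,\dots,\partial^{2N}x_n)+(\partial x_1,\dots,\partial x_n)^{2N}.$$
Its cosupport lies in $\Sing\Ff$. By \eqref{eq: orders}, $\ord_b\mathfrak a\geq2N(m_b-1)\geq Nm_b$.

The linear part of $\partial$ at a singular point is not nilpotent, because $\Ff$ is log canonical \cite[Fact I.ii.4]{MP13}. So at each point of its cosupport, $\mathfrak a$ contains the equation of a smooth hypersurface. A smooth hypersurface in a smooth variety forms a canonical pair. Hence the discrepancy of every exceptional divisor $E$ over the open set is at least $\ord_E\mathfrak a$.

Let $X'$ be a smooth model that principalizes all these ideals. The divisors they define are exceptional, so $\ord_bK_{X'/X}\geq\ord_b\mathfrak a\geq Nm_b$.
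\end{proof}

\section{Proofs of the main theorems}\label{sec: proofs}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $h\colon X_0\to X$ be an admissible resolution, $\Ff_0:=h^{-1}\Ff$, and $K:=tK_{\Ff}+(1-t)K_X$. We enlarge $Z$ finitely many times during the proof. Since $(X,\Ff,t)$ is canonical,
\begin{equation}\label{eq: canonical}
K\cdot B\leq tK_{\Ff_0}\cdot B+(1-t)K_{X_0}\cdot B
\end{equation}
for all curves that do not map into $Z$.

Suppose that we are in one of the cases (1)--(3) of Definition \ref{defn: admissible}. We claim that there is a smooth projective model $X'\to X_0$ with
\begin{equation}\label{eq: comparison}
K\cdot B\leq K_{X'}\cdot B\quad\text{for all tangent curves that do not map into }Z.
\end{equation}
In case (1) this follows from \eqref{eq: canonical}, Proposition \ref{prop: corank one} and $K_{X'/X_0}\geq0$. In cases (2) and (3) we take $X'=X_0$ and use \eqref{eq: bott}. There are no residues in case (2). There are none in case (3) either, because a tangent curve outside a proper closed subset lies in a smooth fibre. Now apply Theorem \ref{thm: ambient} to $X'$, with $Y=B$ and with the pullback of $A$, which is big.

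In case (4), choose $N$ so large that $(h^*A-K_{X_0})\cdot B\leq N\epsilon A\cdot B$ for all curves that do not map into $Z$. This is possible because $h^*A$ is big. Let $X'$ be given by Proposition \ref{prop: rank one}, and put $\chi:=\max\{2g(B)-2,0\}$. Theorem \ref{thm: ambient} on $X'$ gives a constant $c'$ with $K_{X'}\cdot B\leq c'\chi+A\cdot B$. Hence
$$K_{\Ff_0}\cdot B\leq\Big(1+\frac{c'}N\Big)\chi+\epsilon A\cdot B.$$
We conclude by \eqref{eq: canonical} and by Theorem \ref{thm: ambient} on $X_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: subvarieties}]
Since $K$ is big, there is $\epsilon>0$ such that $K\cdot B\geq2\epsilon A\cdot B$ for all curves outside a proper closed subset. Theorem \ref{thm: main} then gives
$$\epsilon A\cdot B\leq c\max\{2g(B)-2,0\}$$
for all tangent curves that do not map into $Z$. This proves the theorem for curves. It also shows that no tangent subvariety $Y\not\subset Z$ is uniruled.

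Let $\dim Y=s\geq2$. Then we are in one of the cases (1)--(3), and \eqref{eq: comparison} holds. We enlarge $Z$ so that it contains the image of the closed subset given by Theorem \ref{thm: ambient} for $X'$. Let $Y'$ be any smooth projective model of $Y$ that maps to $X'$, and let $H$ be an ample divisor on $Y'$. Let $B$ be a general complete intersection curve of large multiples of $H$.

By Miyaoka's theorem \cite{Miy87}, $\Omega_{Y'}|_B$ is nef because $Y'$ is not uniruled. So $\mu^+(\Omega_{Y'}|_B)\leq K_{Y'}\cdot B$. The curve $B$ is tangent to $\Ff$. By \eqref{eq: comparison} and Theorem \ref{thm: ambient}, there is a constant $c$, independent of $Y$, such that
\begin{equation}\label{eq: mixed}
\epsilon A\cdot H^{s-1}\leq cK_{Y'}\cdot H^{s-1}.
\end{equation}
By continuity, \eqref{eq: mixed} holds for every nef class $H$ on $Y'$.

The divisor $K_{\widetilde Y}$ is pseudo-effective \cite{BDPP13}. Let $\delta>0$ be rational. Then $K_{\widetilde Y}+\delta A$ is big, and it is the log canonical divisor of a klt pair. So it has an ample model \cite{BCHM10}. Choose $Y'$ dominating $\widetilde Y$ and this model, and let $H$ be the pullback of the ample divisor. The difference $K_{Y'}+\delta A-H$ is exceptional over the ample model. By \eqref{eq: mixed} and the Khovanskii--Teissier inequality,
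$$H^s=(K_{Y'}+\delta A)\cdot H^{s-1}\geq\frac\epsilon cA\cdot H^{s-1}\geq\frac\epsilon c(A^s\cdot Y)^{1/s}(H^s)^{(s-1)/s}.$$
Thus $\vol(K_{\widetilde Y}+\delta A)=H^s\geq(\epsilon/c)^sA^s\cdot Y$. Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: threefold}]
The structure $(X,\Ff,1)$ is canonical, and $\Ff\neq0$ because $K_{\Ff}$ is big. If $\Ff$ has rank one or three, then it is admissible. If it has rank two, then it has an admissible resolution by \cite{Can04}. We apply Theorem \ref{thm: subvarieties}.
\end{proof}

\end{document}
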